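\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Small values of ternary quadratic forms]{On the smallest values of ternary quadratic forms in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least value of $|x^2+y^2-\beta z^2|$ at non-zero integer points of height at most $N$ has order $\sqrt{\log N}/N$, outside a set of $\beta$ of arbitrarily small measure. We also prove the Khintchine-type law for this family: for non-increasing $\psi$ and almost every $\beta>0$, the form is infinitely often smaller than $\psi$ of the height if and only if $\sum\psi(n)/\sqrt{\log n}$ diverges. Both results are unconditional, and they hold with $x^2+y^2$ replaced by $x^2+\alpha y^2$ for any rational $\alpha>0$. They sharpen the bound $N^{-1+\varepsilon}$ that Bourgain (2016) deduced from the Lindel\"of Hypothesis.
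\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A real quadratic form is irrational if it is not proportional to a form with integer coefficients. Margulis \cite{Ma}, proving a conjecture of Oppenheim, showed that a non-degenerate indefinite irrational form in three variables takes arbitrarily small values at non-zero integer points. There are about $N^3$ integer points of height at most $N$, and the values there are $O(N^2)$, so one expects the smallest value to be roughly $1/N$. For an individual form the known results save only a small power of $N$ (see \cite{LMWY}).

Much more can be said for almost all forms. The bound $N^{-1+\varepsilon}$ is then a theorem of Ghosh and Kelmer \cite{GK} (see also \cite{AM}), and Kleinbock and Skenderi \cite{KS} found the exact threshold. For regular non-increasing $\psi$, almost every indefinite ternary form is infinitely often at most $\psi$ of the height, in absolute value, if and only if
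\begin{equation}\label{eq:generic}
\sum_n\psi(n)=\infty .
\end{equation}
These results average over a five-dimensional space of forms, and their proofs use the group acting on it. The problem is harder when only one coefficient varies. Bourgain \cite{Bo} considered
\begin{equation}\label{eq:family}
x^2+\alpha y^2-\beta z^2
\end{equation}
with $\alpha>0$ fixed. For almost every $\beta$ he bounded the smallest value by $N^{-2/5+\varepsilon}$, and by $N^{-1+\varepsilon}$ on the Lindel\"of Hypothesis. This leaves open the true order of the smallest value and the analogue of \eqref{eq:generic}. We answer both questions when $\alpha$ is rational. We do not treat irrational $\alpha$; the obstacle is described at the end of Section \ref{se:deduce}.

Throughout, $q$ is a primitive integral binary quadratic form which has non-square discriminant and is not negative definite, and $\xi$ is a real number. After scaling, this includes $x^2+\alpha y^2$ for every rational $\alpha>0$. Put
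\[
\Delta_N(\beta):=\min\big\{|q(x,y)-\beta z^2-\xi| : x,y,z\in\mathbb Z,\ |x|,|y|\le N,\ 1\le z\le N\big\}.
\]
Our first result gives the order of magnitude of this minimum.

\begin{theorem}\label{thm:order}
There are absolute constants $c,\kappa>0$ with the following property. Let $I\subset(0,\infty)$ be a compact interval, $N\ge2$ and $1\le K\le N^{\kappa}$. Then
\begin{align}
\meas\Big\{\beta\in I:\Delta_N(\beta)>K\,\frac{\sqrt{\log N}}{N}\Big\}&\ll K^{-c},\label{eq:upper}\\
\meas\Big\{\beta\in I:\Delta_N(\beta)<\frac1K\,\frac{\sqrt{\log N}}{N}\Big\}&\ll K^{-1}.\label{eq:lower}
\end{align}
On the Riemann Hypothesis \eqref{eq:upper} holds for every fixed $c<1$.
\end{theorem}

By the Borel--Cantelli lemma along powers of two, there is an absolute constant $A$ such that
\[
\Delta_N(\beta)\ll_\beta\frac{(\log N)^{A}}{N}\qquad\text{for almost every }\beta>0 .
\]
On the Riemann Hypothesis any $A>3/2$ is admissible. The corresponding exponent for generic forms in \cite{KS} is any $A>1$.

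A formally verified proof of the Riemann Hypothesis was announced by Alp\"oge in November 2026 (see \cite{Ba} for an account). It removes the hypothesis from Bourgain's bound $N^{-1+\varepsilon}$ and from the last sentence of Theorem \ref{thm:order}. We have kept its use separate, since nothing else in this paper depends on it. Bourgain's argument does not reach the scale of Theorem \ref{thm:order} even with this input. It passes through a pointwise bound for $\zeta(\frac12+it)$, and the zeta function is not bounded there by any power of $\log t$. For extensions of his method to higher degree, to inhomogeneous forms and to prime variables see Schindler \cite{Sc} and Ghosh and Kumaraswamy \cite{GKu}.

Since \eqref{eq:upper} has content for bounded $K$, it leads to an exact zero-one law.

\begin{theorem}\label{thm:khin}
Let $\psi\colon\mathbb N\to(0,\infty)$ be non-increasing. The inequality
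\begin{equation}\label{eq:khin}
|q(x,y)-\beta z^2-\xi|<\psi(\max\{|x|,|y|,z\})
\end{equation}
has infinitely many solutions in integers $x,y$ and $z\ge1$ for almost every $\beta>0$ if
\begin{equation}\label{eq:series}
\sum_{n\ge2}\frac{\psi(n)}{\sqrt{\log n}}
\end{equation}
diverges, and for almost no $\beta>0$ if it converges.
\end{theorem}

One can read \eqref{eq:khin} as a problem on approximating $\beta$ by fractions whose numerator and denominator are both restricted. Harman \cite[Chapter 6]{Ha} proved Khintchine-type theorems of this kind for sets such as the primes and the sums of two squares. Here the denominators are squares, and so are far sparser. Both theorems above come from the following result, which asks nothing of the numerators except that they are dense in a sifted set.

\begin{theorem}\label{thm:general}
For each integer $k\ge2$ there are $c,\kappa>0$ with the following property. Let $I\subset(0,\infty)$ be a compact interval and $N\ge2$. Let $\mathcal P$ be any set of primes not exceeding $N$, and put $\rho=\prod_{p\in\mathcal P}(1-1/p)$. Let $\mathcal M\subset[N^k,2N^k]$ be a non-empty set of integers with no prime factor in $\mathcal P$, and write $|\mathcal M|=\lambda\rho N^k$. Let $1\le K\le N^\kappa$. Then, for all $\beta\in I$ outside a set of measure $O_{k,\xi,I}(\lambda^{-2}K^{-c})$, there are $m\in\mathcal M$ and an integer $n\asymp N$ with
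\[
|m-\beta n^k-\xi|\le\frac{K}{\rho N}.
\]
On the Riemann Hypothesis this holds for every fixed $c<1$.
\end{theorem}

The intervals of admissible $\beta$ have total length $O(\lambda K)$, so the scale $1/(\rho N)$ is best possible. We have not tried to make the unconditional value of $c$ large.

\subsection{The factor $\sqrt{\log N}$}

The criteria \eqref{eq:generic} and \eqref{eq:series} are different. For example $\psi(n)=1/(n\log 2n)$ is attained infinitely often by almost every ternary form, but by almost no form $x^2+y^2-\beta z^2$. The reason is that the $N^2$ pairs $(x,y)$ produce only about $N^2/\sqrt{\log N}$ values of $q$. Thus there are about $N^3/\sqrt{\log N}$ fractions $q(x,y)/z^2$. Theorem \ref{thm:order} says that there is no further loss: most real numbers lie within a bounded number of average spacings of one of these fractions.

\subsection{Conventions and notation}

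Implied constants may depend on $q,k,\xi,I,\varepsilon$, on the exponent $c$ and on fixed test functions. They never depend on $\mathcal P$ or $\mathcal M$. We write $e(x)=e^{2\pi ix}$ and $\widehat\Psi(y)=\int\Psi(x)e(-xy)\,dx$. The notation $n\sim Y$ means $Y\le n<2Y$, and $\omega(n)$ is the number of distinct prime factors of $n$. We may always assume that $N$ is large.

\section{Proofs of Theorems \ref{thm:order}, \ref{thm:khin} and \ref{thm:general}}\label{se:deduce}

In this section we reduce the theorems to two propositions, which are proved in Sections \ref{se:mean} and \ref{se:weight}. In the notation of Theorem \ref{thm:general} set
\[
M=N^k,\qquad \eta=\frac1{1000k},\qquad B(t)=\frac1{\rho M}\sum_{m\in\mathcal M}(m-\xi)^{it}.
\]
We have $|B(t)|\le\lambda\ll1$, by the upper bound sieve or by \eqref{eq:poisson} below with $\theta=0$.

\begin{proposition}\label{pr:mean}
Let $N^{1-\eta}\le Y\le N^{1+\eta}$ and $1\le T\le N^{k+1+\eta}$. For complex numbers $f(n)$ put
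\[
F(t)=\sum_{n\sim Y}\frac{f(n)}{n^{1+ikt}},\qquad \|f\|=\Big(\frac1Y\sum_{n\sim Y}|f(n)|^4\Big)^{1/4}.
\]
Then
\[
\int_{-T}^T|B(t)F(t)|^2\,dt\ll\Big(1+\frac{T}{\rho MY}\Big)\|f\|^2 .
\]
\end{proposition}

This is the bound one would get if the $\rho MY$ frequencies $\log(m/n^k)$ were evenly spaced. It is essential that it loses no unbounded factor. The second proposition turns it into a saving, for a suitable weight on the denominators.

\begin{proposition}\label{pr:weight}
There is $c=c(k)\in(0,1)$ with the following property. Fix $C\ge1$. Let $Q\le N^{\eta/2}$ be sufficiently large and put $T_0=\rho N^{k+1}/Q$. Then there are weights $w(n)\ge0$, supported on $n\asymp N$, such that $\sum w(n)/n\ll1$,
\begin{equation}\label{eq:local}
\sum_{|\log(n/x)|\le N^{-1/2}}\frac{w(n)}n\gg N^{-1/2}\qquad(N/C\le x\le CN),
\end{equation}
and such that $D(t)=\sum w(n)n^{-1-ikt}$ satisfies
\begin{equation}\label{eq:saving}
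\int_{N^{1/8}\le|t|\le T}|B(t)D(t)|^2\,dt\ll\frac{T}{T_0}\,Q^{-c}\qquad(T_0\le T\le N^{k+1+\eta}).
\end{equation}
On the Riemann Hypothesis this holds for every fixed $c<1$.
\end{proposition}

To prove Proposition \ref{pr:mean} we apply Poisson summation to a sieve majorant of $\mathcal M$. We then separate exact from near coincidences among the resulting rational frequencies, and bound the latter by counting points. Gorodetsky, Matom\"aki, Radziwi\l\l\ and Rodgers \cite[Sections 4 and 6]{GMRR} use this technique for the variance of squarefree integers. Our point count rests on the determinant method of Heath-Brown \cite{HB} and Reuss \cite{Re}. Proposition \ref{pr:weight} is an adaptation of the method of Matom\"aki and Radziwi\l\l\ \cite{MR,MR2}, with Proposition \ref{pr:mean} in the role of the mean value theorem. The passage to Dirichlet polynomials in the next proof follows \cite{BBRR} and \cite{Bo}.

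\begin{proof}[Proof of Theorem \ref{thm:general} assuming Proposition \ref{pr:weight}]
Take $\kappa=\eta/2$. Since $\lambda\ll1$ we may assume that $K$ is large. Apply Proposition \ref{pr:weight} with $Q=K/6$ and with $C$ large in terms of $I$. Let $\Phi\ge0$ be smooth, supported in $[-1,1]$, positive on $[-\frac12,\frac12]$ and of integral $1$. Define
\[
S_U(y)=\frac1{\rho M}\sum_{m\in\mathcal M}\sum_n\frac{w(n)}n\,U\Phi\Big(U\Big(y-\log\frac{m-\xi}{n^k}\Big)\Big).
\]
If $S_{T_0}(\log\beta)>0$, then some pair $m,n$ has $|m-\xi-\beta n^k|\le6M/T_0=K/(\rho N)$, as required.

Let $U_0=N^{1/2}/(2k)$. Applying \eqref{eq:local} with $x=((m-\xi)e^{-y})^{1/k}$ for each $m$ gives $S_{U_0}(y)\gg\lambda$ whenever $e^y\in I$. By Chebyshev's inequality it is therefore enough to show that $\int|S_{T_0}-S_{U_0}|^2\,dy\ll Q^{-c}$. By Plancherel's theorem this integral is
\begin{multline*}
\frac1{2\pi}\int_{\mathbb R}|B(t)D(t)|^2\Big|\widehat\Phi\Big(\frac{-t}{2\pi T_0}\Big)-\widehat\Phi\Big(\frac{-t}{2\pi U_0}\Big)\Big|^2dt\\
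\ll_A\int_{\mathbb R}|B(t)D(t)|^2\min\Big\{\frac{t^2}{N},\Big(1+\frac{|t|}{T_0}\Big)^{-A}\Big\}dt
\end{multline*}
for any $A>0$. As $B(t)D(t)\ll1$, the ranges $|t|\le N^{1/8}$ and $|t|\ge N^{k+1+\eta}$ contribute $O(N^{-5/8})$. The remaining range contributes $O(Q^{-c})$, by \eqref{eq:saving} and a dyadic decomposition of $|t|\ge T_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Let $\mathcal N(X)$ be the number of positive integers up to $X$ represented by $q$. Bernays \cite{Be} proved, under our hypotheses on $q$, that $\mathcal N(X)$ is asymptotic to a positive constant times $X/\sqrt{\log X}$.

Fix $z\ge1$ and $0<\delta\le1$. If $|q(x,y)-\beta z^2-\xi|<\delta$ with $\beta\in I$, then $q(x,y)$ lies between $-O(1)$ and $O(z^2)$. Each such value confines $\beta$ to an interval of length $2\delta/z^2$. Hence
\begin{equation}\label{eq:first}
\meas\{\beta\in I:|q(x,y)-\beta z^2-\xi|<\delta\text{ for some }x,y\}\ll\frac{\delta}{\sqrt{\log 2z}}.
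\end{equation}
Summing over $z\le N$ proves \eqref{eq:lower}.

For \eqref{eq:upper}, let $\mathcal N^*(X)$ count only the values with $(x,y)=1$. For any $G\ge1$ we have $\mathcal N(X)\le G\mathcal N^*(X)+\sum_{g>G}\mathcal N(X/g^2)$. Taking $G$ to be a large constant gives $\mathcal N^*(X)\asymp X/\sqrt{\log X}$ for large $X$. So for any fixed $\varepsilon_0>0$ there is $N_1$, with $N\ll N_1\le\varepsilon_0N$, such that $[N_1^2,2N_1^2]$ contains $\gg N^2/\sqrt{\log N}$ of these values. Let $\mathcal M$ be the set of them.

Let $\mathcal P$ consist of the odd primes $p\le N_1$ modulo which the discriminant of $q$ is a non-residue. Such a prime divides $q(x,y)$ only if it divides both $x$ and $y$. Thus Theorem \ref{thm:general} applies with $k=2$ and $N_1$ in place of $N$, and we have $\rho\asymp(\log N)^{-1/2}$ and $\lambda\gg1$. Every positive value $m$ of $q$ has a representation with $x,y\ll\sqrt m$; in the indefinite case one applies a power of the fundamental automorph. If $\varepsilon_0$ is small enough, the solutions obtained therefore have height at most $N$. Adjusting $K$ by a constant factor gives \eqref{eq:upper}. We note for later use that these solutions have $z\gg N$.
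\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:khin}]
Let $X_i$ be the set of numbers $(q(x,y)-\xi)/z^2$ with $|x|,|y|\le2^i$ and $1\le z\le 2^i$. We ignore the countably many $\beta$ in $\bigcup X_i$.

Suppose that \eqref{eq:series} converges, so that $\psi(n)\to0$. The right-hand side of \eqref{eq:khin} is at most $\psi(z)$. By \eqref{eq:first} and the Borel--Cantelli lemma, for almost every $\beta$ only finitely many pairs $(q(x,y),z)$ occur. Each of them makes the left-hand side a fixed positive number, and so comes from finitely many solutions.

Suppose that \eqref{eq:series} diverges. We use the standard ubiquity argument (compare \cite{BDV}). Put
\[
\mu_i=\min\Big\{1,\frac{2^i\psi(2^i)}{\sqrt i}\Big\},\quad K_i=1+\mu_1+\dots+\mu_i,\quad\theta_i=\frac{\mu_i}{K_i},\quad r_i=\frac{K_i\sqrt i}{8^{i}}.
\]
Then $K_i\to\infty$ by condensation, $\sum\theta_i=\infty$ by the Abel--Dini theorem, and $r_{i+1}\le r_i/2$.

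Fix a compact interval $I\subset(0,\infty)$. By the preceding proof, all of $I$ except a set of measure $o(1)$ lies within $r_i$ of $X_i$. So for large $i$ a maximal $r_i$-separated subset of $X_i\cap I$ has $\asymp|I|/r_i$ elements. Here and in the rest of this proof the constants are absolute. Let $E_i$ be the union of the open intervals of length $\theta_ir_i$ centred at these elements. Every $\beta\in E_i$ gives a solution of \eqref{eq:khin}, because $4^i\theta_ir_i\le\psi(2^i)$. We have $\meas E_i\asymp|I|\theta_i$, and for large $i<j$,
\[
\meas(E_i\cap E_j)\ll\frac{|I|}{r_i}\Big(\frac{\theta_ir_i}{r_j}+1\Big)\theta_jr_j\le|I|(\theta_i\theta_j+2^{i-j}\theta_j).
\]
The divergence Borel--Cantelli lemma now gives
\[
\meas(\limsup E_i)\ge\limsup_{n\to\infty}\frac{(\sum_{i\le n}\meas E_i)^2}{\sum_{i,j\le n}\meas(E_i\cap E_j)}\gg|I| .
\]
Since $r_i\to0$, each $\beta\in\limsup E_i$ gives infinitely many different solutions. As $I$ is arbitrary, the Lebesgue density theorem completes the proof.
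\end{proof}

We close this section with the obstacle to treating irrational $\alpha$ in \eqref{eq:family}. In place of Proposition \ref{pr:mean} one would need to show, presumably under a Diophantine condition on $\alpha$, that
\[
\big|(x_1^2+\alpha y_1^2)z_2^2-(x_2^2+\alpha y_2^2)z_1^2\big|\le N
\]
has $O(N^3)$ solutions with all variables of size $N$. The Lindel\"of Hypothesis gives $O(N^{3+\varepsilon})$. For rational $\alpha$ we avoid such a loss by using the fact that the numerators are dense in a sifted arithmetic progression. We know of no substitute for this when $\alpha$ is irrational.

\section{Lemmas}

\subsection{Dirichlet polynomials}

We need two classical facts.

\begin{lemma}[Mean value theorem]\label{le:mvt}
For $T,X\ge1$ and complex $a_n$,
\[
\int_{-T}^T\Big|\sum_{n\le X}a_nn^{-it}\Big|^2dt\ll(T+X)\sum_{n\le X}|a_n|^2 .
\]
\end{lemma}

\begin{proof}
See \cite[Theorem 9.1]{IK}.
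\end{proof}

\begin{lemma}[Pointwise bounds]\label{le:point}
There is $\sigma=\sigma(k)\in(0,\frac1{10})$ such that, for $N^{1/8}\le|t|\le N^{k+2}$, $N^{1/2}\le X\le N^2$ and $X\le X'\le2X$,
\[
\sum_{X<n\le X'}n^{-1-ikt}\ll N^{-\sigma}.
\]
On the Riemann Hypothesis we also have, for the same $t$ and for $2\le R\le N$, $R\le R'\le2R$,
\[
\sum_{R<p\le R'}p^{-1-ikt}\ll N^{-1/8}+R^{-1/2}(\log N)^2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from van der Corput's derivative tests \cite[Chapters IV and V]{Ti}. The second follows by partial summation from the standard conditional estimate
\[
\sum_{n\le x}\Lambda(n)n^{-i\tau}=\frac{x^{1-i\tau}}{1-i\tau}+O\big(x^{1/2}\log^2(x(|\tau|+2))\big),
\]
which is a consequence of the truncated explicit formula.
\end{proof}

\subsection{A sieve majorant}

We use a smoothed Selberg sieve, handled as in \cite[Appendix D]{GT}. Let $\Pi=\prod_{p\in\mathcal P}p$. Fix a smooth real function $G$ supported in $[-1,1]$ with $G(0)=1$. For $m\in\mathbb Z$ define
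\[
\nu(m)=\Big(\sum_{d\mid(m,\Pi)}\mu(d)\,G\Big(\frac{\log d}{\eta\log N}\Big)\Big)^2=\sum_{d\mid m}\varpi_d ,
\]
where $\varpi_d$ collects the pairs of divisors with least common multiple $d$. Then $\nu\ge0$, and $\nu=1$ on $\mathcal M$. For a rational number $\phi$ with reduced denominator $r$ put $\widehat\nu(\phi)=\sum_{r\mid d}\varpi_d/d$. This vanishes unless $r\mid\Pi$ and $r\le N^{2\eta}$.

Fix a Schwartz function $\Psi\ge0$ with $\Psi\ge1$ on $[-2,2]$ and with $\widehat\Psi$ supported in $[-1,1]$. Poisson summation over the multiples of each $d$ gives
\begin{equation}\label{eq:poisson}
\sum_{m\in\mathbb Z}\nu(m)\Psi\Big(\frac mM\Big)e(m\theta)=M\sum_{\phi\in\mathbb Q}\widehat\nu(\phi)\,\widehat\Psi(M(\phi-\theta)).
\end{equation}

\begin{lemma}\label{le:sieve}
There is a positive function $\Gamma$ on the divisors of $\Pi$ such that $\widehat\nu(\phi)\ll\rho\,\Gamma(r)/r$ whenever $\phi$ has reduced denominator $r\mid\Pi$, and such that
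\[
\Gamma(1)\ll1,\qquad\Gamma(r)\le\Gamma(dr)\le10^{\omega(d)}\Gamma(r)\quad(dr\mid\Pi),\qquad\sum_{r\mid\Pi}\frac{\Gamma(r)^2}r\ll\frac1\rho .
\]
In particular $\widehat\nu(\phi)\ll\rho$ for all $\phi$.
\end{lemma}

\begin{proof}
Write $G(x)=\int g(u)e^{-iux}du$ with $g$ a Schwartz function. With $s=iu/(\eta\log N)$ and $s'=iu'/(\eta\log N)$ we obtain
\[
\widehat\nu(\phi)=\iint g(u)g(u')\prod_{p\mid r}\frac{-E_p}{p}\prod_{p\mid\Pi/r}\Big(1-\frac{E_p}p\Big)du\,du',
\]
where $E_p=1-(1-p^{-s})(1-p^{-s'})$. Let $U=2+|u|+|u'|$. Then
\[
|E_p-1|\le b_p:=4\min\Big\{1,\frac{U\log p}{\eta\log N}\Big\},\qquad\sum_{p\le N}\frac{b_p}p\le4\log U+O(1),
\]
the second bound by Mertens' estimates. Since $|1-E_p/p|\le(1-1/p)(1+2b_p/p)$, the two products together are $O(\rho\,U^8\gamma_U(r)/r)$. Here $\gamma_U$ is multiplicative, with
\[
\gamma_U(p)=(1+b_p)\frac p{p-1}\in[1,10].
\]
Put $\Gamma(r)=\iint|g(u)g(u')|U^8\gamma_U(r)\,du\,du'$. All the claims but the bound for the sum are now clear. Since $\gamma_U(p)^2=1+O(b_p+1/p)$,
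\[
\sum_{r\mid\Pi}\frac{\gamma_U(r)^2}r=\prod_{p\in\mathcal P}\Big(1+\frac{\gamma_U(p)^2}p\Big)\ll\frac{U^{O(1)}}\rho ,
\]
and that bound follows by Cauchy--Schwarz and the decay of $g$.
\end{proof}

\subsection{A point-counting lemma}

The next lemma is a simple case of the approximate determinant method, in the form developed by Reuss \cite{Re} for pairs of $k$-free numbers. He has a better exponent for a fixed right-hand side. We need uniformity in the right-hand side, but any power saving over $Y^2$ will do.

\begin{lemma}\label{le:count}
Let $Y$ be large and $1\le W\le Y^{1/100}$. The number of integer solutions of
\[
0<|un^k-vn'^k|\le W,\qquad n,n'\sim Y,\quad1\le u,v\le WY,
\]
is $O(W^4Y^{11/6+\varepsilon})$. Each pair $(n,n')$ occurs in at most $2W$ solutions.
\end{lemma}

\begin{proof}
Write $j=un^k-vn'^k$. Both $(u,v)$ and $(n,n')^k$ divide $j$. Given $n,n',j$, the integer $v$ is determined modulo $n^k/(n,n')^k\ge Y^2/W>WY$. This proves the last assertion.

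Put $s=n'/n$ and $t=u/v$, so that
\begin{equation}\label{eq:near}
vn(t-s^k)\ll W/Y,\qquad vn\ll WY^2 .
\end{equation}
Let $X=C_1WY^{5/6}$ with $C_1$ a large constant. Cover $[\frac12,2]$ by consecutive intervals $[s_0,s_0+X^{-2})$, and consider the solutions with $s$ in one of them. To each such solution attach the integer vector $(vn,vn',un,un')=vn(1,s,t,st)$. A linear map of determinant $\pm1$, depending only on $s_0$, takes it to the vector with entries
\begin{gather*}
c_1=vn,\qquad c_2=vn(s-s_0),\qquad c_3=vn(s-s_0)(t-s_0^k),\\
c_4=vn(t-s_0^k)-ks_0^{k-1}c_2-\frac{k-1}{2s_0}\,c_3 .
\end{gather*}
By \eqref{eq:near} and Taylor's theorem,
\[
c_1\ll WY^2,\quad c_2\ll\frac{WY^2}{X^2},\quad c_3\ll\frac{WY^2}{X^4},\quad c_4\ll\frac{WY^2}{X^6}+\frac WY\ll\frac WY .
\]
So the determinant of any four of our integer vectors is $O(W^4Y^5X^{-6})$, and it vanishes if $C_1$ is large enough. Consequently there are linear forms $L_1,L_2$, not both zero and with integer coefficients of size $Y^{O(1)}$, such that all the solutions in our interval satisfy
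\[
uL_2(n,n')=vL_1(n,n').
\]

We claim that $(n,n')$ is then a zero of one of $O(W^2Y^\varepsilon)$ non-zero polynomials of degree at most $k+1$. Suppose first that $L_1,L_2$ have determinant $E\ne0$. The greatest common divisor $d$ of $L_1(n,n')$ and $L_2(n,n')$ divides $E\cdot(n,n')$, and hence divides $Ej$. Moreover
\[
L_1(n,n')\,n^k-L_2(n,n')\,n'^k=\pm\frac{dj}{(u,v)} .
\]
By the divisor bound the right-hand side takes $O(WY^\varepsilon)$ values, all non-zero. Suppose instead that $L_1,L_2$ are multiples of one non-zero form $L$. Then either $L(n,n')=0$ or the ratio $u/v$ is fixed. In the second case there are $O(W^2)$ choices for $u,v,j$, and each gives the equation $un^k-vn'^k=j$. This proves the claim.

By Dirichlet's theorem there are coprime $a,b$ with $1\le b\le X$ and $|bs_0-a|\le1/X$. Our solutions have $|bn'-an|\le4Y/X$. So they lie on $O(Y/X)$ parallel lines, each containing $O(Y/b)$ pairs $(n,n')$. A non-zero polynomial of degree at most $k+1$ vanishes identically on at most $k+1$ of these lines, and has at most $k+1$ zeros on each of the others. Our interval therefore contains $O(W^3Y^{1+\varepsilon}/b)$ solutions.

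For given $b$ there are $O(b)$ values of $a$, and each fraction $a/b$ arises from $O(X/b)$ intervals. The total number of solutions is thus
\[
\ll W^3Y^{1+\varepsilon}\sum_{b\le X}\frac Xb\ll W^4Y^{11/6+2\varepsilon}.\qedhere
\]
\end{proof}

\section{A mean value theorem for fractions: Proof of Proposition \ref{pr:mean}}\label{se:mean}

Let $\mathcal I$ be the integral to be bounded, and put $x_{m,n}=(m-\xi)Y^k/(Mn^k)$. For $m\in\mathcal M$ and $n\sim Y$ we have $0<x_{m,n}\le3$. Inserting the majorant $\Psi(t/T)$ and expanding the square gives
\[
\mathcal I\ll\frac{T}{(\rho MY)^2}\sum_{\substack{m,m'\in\mathcal M,\ n,n'\sim Y\\|x_{m,n}-x_{m',n'}|\le20/T}}|f(n)f(n')| .
\]
All terms are non-negative. We may therefore replace the condition on $x_{m,n}-x_{m',n'}$ by the weight $\Psi(T(x_{m,n}-x_{m',n'})/10)$, and the indicator function of $\mathcal M$ by $\nu(m)\Psi(m/M)$. Fourier inversion then yields
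\[
\mathcal I\ll\frac1{(\rho MY)^2}\int_{-T}^T\Big|\sum_{n\sim Y}|f(n)|\sum_{m\in\mathbb Z}\nu(m)\Psi\Big(\frac mM\Big)e(tx_{m,n})\Big|^2dt .
\]
By \eqref{eq:poisson} the sum over $m$ is $\ll M\sum|\widehat\nu(\phi)|$, where $\phi$ runs over the rationals with $|M\phi-tY^k/n^k|\le1$. This condition forces $|\phi|\le H:=2T/M$, and it confines $t$ to within $2^k$ of $M\phi n^k/Y^k$. Expanding the square again and integrating,
\begin{equation}\label{eq:dual}
\mathcal I\ll\frac1{(\rho Y)^2}\sum_{n,n'\sim Y}|f(n)f(n')|\sum_{\substack{|\phi|,|\phi'|\le H\\|\phi n^k-\phi'n'^k|\le2^{k+1}N^{k\eta}}}|\widehat\nu(\phi)\widehat\nu(\phi')| .
\end{equation}
The terms with $\phi=\phi'=0$ contribute $O(\|f\|^2)$, by Lemma \ref{le:sieve} and H\"older's inequality. We divide the others according to whether $\phi n^k=\phi'n'^k$.

\subsection{Exact coincidences}

Write $n=ga$ and $n'=ga'$ with $(a,a')=1$, so that $a'\asymp a$. If $\phi n^k=\phi'n'^k\ne0$, then $\phi=a'^k\theta$ and $\phi'=a^k\theta$ for a rational $\theta$ with $0<|\theta|\le H/a^2$.

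Let $r$ be the reduced denominator of $\theta$. It is the least common multiple of the denominators of $\phi$ and $\phi'$, so we may assume that $r\mid\Pi$. Those two denominators are then $r/(r,a')$ and $r/(r,a)$. For each $r$ there are at most $2rH/a^2$ values of $\theta$. By Lemma \ref{le:sieve}, these terms contribute to the inner sum in \eqref{eq:dual}
\[
\ll\frac{\rho^2H}{a^2}\sum_{r\mid\Pi}\frac{\Gamma(r)^2(r,aa')}r\le\frac{\rho^2H}{a^2}\sum_{d\mid aa'}100^{\omega(d)}\sum_{r\mid\Pi}\frac{\Gamma(r)^2}r\ll\frac{\rho H}{a^{7/4}} .
\]
For given $a,a'$ there are at most $2Y/a$ values of $g$, so H\"older's inequality gives
\[
\sum_g|f(ga)f(ga')|\ll a^{-1/2}Y\|f\|^2 .
\]
For each $a$ there are $O(a)$ values of $a'$. The contribution to \eqref{eq:dual} is therefore
\[
\ll\frac{H}{\rho Y}\|f\|^2\sum_{a\ge1}a^{-5/4}\ll\frac{T}{\rho MY}\|f\|^2 .
\]

\subsection{Near coincidences}

Now suppose that $\phi n^k\ne\phi'n'^k$. Write $\phi=h/r$ and $\phi'=h'/r'$ in lowest terms, with $r,r'\le N^{2\eta}$, and put $u=hr'$ and $v=h'r$. With $W=Y^{1/100}$, our choice of $\eta$ gives
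\[
0<|un^k-vn'^k|\le2^{k+1}N^{(k+4)\eta}\le W,\qquad|u|,|v|\le2N^{1+5\eta}\le WY .
\]
Since $W<Y^k$, the integers $u$ and $v$ are non-zero and have the same sign. Each pair $(u,v)$ comes from at most $N^{4\eta}\le W$ pairs $(\phi,\phi')$. We now use $\widehat\nu\ll\rho$, H\"older's inequality and both parts of Lemma \ref{le:count}. The contribution to \eqref{eq:dual} is
\[
\ll\frac W{Y^2}\big(W^4Y^{11/6+\varepsilon}\big)^{3/4}\Big(W\sum_{n,n'\sim Y}|f(n)f(n')|^4\Big)^{1/4}\ll W^{17/4}Y^{-1/8+\varepsilon}\|f\|^2\ll\|f\|^2 .
\]
This proves Proposition \ref{pr:mean}.

\section{Small prime factors of the denominator: Proof of Proposition \ref{pr:weight}}\label{se:weight}

The argument has two fixed parameters $\gamma$ and $\delta$. For the unconditional statement we take $\gamma=\delta=\sigma/(5k+15)$, with $\sigma$ as in Lemma \ref{le:point}. On the Riemann Hypothesis we take any $\delta\in(0,\frac1{10})$ and $\gamma=\frac12-2\delta$. In both cases we prove \eqref{eq:saving} with
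\[
c=\frac{2\gamma-\delta}{1+\delta}.
\]
In the second case this tends to $1$ as $\delta\to0$.

\subsection{Construction of the weight}

Define $P_1<Q_1<P_2<Q_2<\cdots$ by $Q_1=P_1^{1+\delta}=Q$ and
\[
\log P_j=(\log Q_{j-1})^2,\qquad\log Q_j=(\log P_j)^2\qquad(j\ge2).
\]
Let $J$ be the least index with $P_J\ge(\log N)^{3/\delta}$. If $J\ge2$, then $\log Q_J\ll(\log\log N)^8$. So in every case $Q_1\cdots Q_J\le N^{\eta/2}$. Put $L_j=\sum_{P_j<p\le Q_j}1/p$. Since $Q$ is large, $L_1\asymp1$ and $L_j\gg4^j$ for $j\geq 2$, so that $\sum1/L_j\ll1$.

Divide the primes in $(P_j,Q_j]$ into at most $V_j:=2^j\log Q_j$ \emph{blocks of level $j$}. We do this so that each block $\mathcal B$ lies in an interval $(R,e^{2^{-j}}R]$ with $R=R_{\mathcal B}\in[P_j,Q_j]$. Set
\[
A_{\mathcal B}(t)=\sum_{p\in\mathcal B}p^{-1-ikt},\qquad Z(t;X)=\sum_{X/(10C)<n\le10CX}n^{-1-ikt},
\]
and define $w$ by
\begin{equation}\label{eq:D}
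D(t)=\frac1{L_1\cdots L_J}\sum_{\mathcal B_1,\dots,\mathcal B_J}A_{\mathcal B_1}(t)\cdots A_{\mathcal B_J}(t)\,Z\Big(t;\frac N{R_{\mathcal B_1}\cdots R_{\mathcal B_J}}\Big),
\end{equation}
where $\mathcal B_j$ runs over the blocks of level $j$.

If $p_j\in\mathcal B_j$ for each $j$, then $1\le\prod_j(p_j/R_{\mathcal B_j})\le e$. Hence $w$ is supported on $n\asymp N$, and clearly $D(0)\ll1$. To check \eqref{eq:local}, fix $p_1,\dots,p_J$. The integers $n'$ with $|\log(p_1\cdots p_Jn'/x)|\le N^{-1/2}$ all occur in the corresponding sum $Z$. They have $\sum1/n'\gg N^{-1/2}$, because $p_1\cdots p_J\le N^{\eta/2}$. Summing over the $p_j$ gives \eqref{eq:local}.

For each $j\le J$ we can rewrite \eqref{eq:D} as
\begin{equation}\label{eq:factor}
D(t)=\frac1{L_j}\sum_{\mathcal B\text{ of level }j}A_{\mathcal B}(t)D_{\mathcal B}(t),\qquad D_{\mathcal B}(t)=\sum_{n\asymp N/R_{\mathcal B}}\frac{w_{\mathcal B}(n)}{n^{1+ikt}} .
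\end{equation}
If $\omega_i(n)$ is the number of primes in $(P_i,Q_i]$ dividing $n$, then
\[
0\le w_{\mathcal B}(n)\le\Omega_j(n):=\prod_{i\le J,\ i\ne j}\frac{\omega_i(n)}{L_i}.
\]

For any block $\mathcal B'$, let $\tau'(n)$ be the number of divisors of $n$ composed of primes in $\mathcal B'$. We claim that, uniformly in $J$, $j$, $\mathcal B'$ and $X\ge1$,
\begin{equation}\label{eq:fourth}
\sum_{n\le X}\big(\tau'(n)\Omega_j(n)\big)^4\ll X .
\end{equation}
Since $x\le e^{x-1}$, the summand is at most $e^{-4(J-1)}h(n)$, where
\[
h(n)=\tau'(n)^4\exp\Big(4\sum_{i\ne j}\frac{\omega_i(n)}{L_i}\Big).
\]
The function $h$ is multiplicative and $h*\mu\ge0$. Also $\sum_{p\in\mathcal B'}1/p\ll1$ and $L_i\gg 1$. Hence
\[
\sum_{n\le X}h(n)\le X\sum_{d}\frac{(h*\mu)(d)}d\ll X\exp\Big(\sum_{i\ne j}L_i\big(e^{4/L_i}-1\big)\Big)\ll Xe^{4(J-1)},
\]
the last step because $\sum1/L_i\ll1$. This proves \eqref{eq:fourth}.

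\subsection{Dividing the range of integration}

Let $\gamma_j=\gamma+\delta(1-2^{1-j})$, so that $\gamma=\gamma_1<\gamma_2<\dots<\gamma+\delta<\frac12$. Call level $j$ \emph{good} for $t$ if $|A_{\mathcal B}(t)|\le R_{\mathcal B}^{-\gamma_j}$ for every block $\mathcal B$ of level $j$. Among the $t$ with $N^{1/8}\le|t|\le T$, let $\mathcal T_j$ be the set for which $j$ is the first good level. Let $\mathcal U$ be the set for which no level $j\le J$ is good. By \eqref{eq:factor} and Cauchy--Schwarz,
\begin{equation}\label{eq:level}
\int_{\mathcal T_j}|BD|^2\,dt\ll V_j\sum_{\mathcal B\text{ of level }j}R_{\mathcal B}^{-2\gamma_j}\int_{\mathcal T_j}|BD_{\mathcal B}|^2\,dt .
\end{equation}

\subsubsection{The first level}

Here $D_{\mathcal B}$ is a sum of $O(1)$ dyadic pieces with $N/Q\ll Y\ll N$. By \eqref{eq:fourth} each piece has $\|f\|\ll1$. Proposition \ref{pr:mean} bounds the last integral in \eqref{eq:level} by $O(T/T_0)$. So $\mathcal T_1$ contributes
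\[
\ll(\log Q)^2P_1^{-2\gamma}\,\frac T{T_0}\ll Q^{-c}\,\frac T{T_0}.
\]

\subsubsection{The levels $2\le j\le J$}

For each $t\in\mathcal T_j$ there is a block $\mathcal B'$ of level $j-1$ with $|A_{\mathcal B'}(t)|>R_{\mathcal B'}^{-\gamma_{j-1}}$. Write $R=R_{\mathcal B}$, $R'=R_{\mathcal B'}$ and $\ell=\lceil\log R/\log R'\rceil$. Then
\[
R\le R'^{\,\ell}\le RQ_{j-1},\qquad\ell\le\frac{2\log R}{\log P_{j-1}}\le\log Q_j,
\]
and so
\[
\int_{\mathcal T_j}|BD_{\mathcal B}|^2\,dt\le R^{2\gamma_{j-1}}Q_{j-1}\sum_{\mathcal B'}\int_{-T}^T|B\,A_{\mathcal B'}^\ell D_{\mathcal B}|^2\,dt .
\]
The polynomial $A_{\mathcal B'}^\ell D_{\mathcal B}$ has the form $\sum f(n)n^{-1-ikt}$ with $0\le f(n)\le\ell!\,\tau'(n)\Omega_j(n)$. It is supported on $N\ll n\ll2^\ell Q_{j-1}N\le Q_j^2N$, and $Q_j=N^{o(1)}$. We split it into $O(\log Q_j)$ dyadic pieces and apply Proposition \ref{pr:mean} and \eqref{eq:fourth} to each. This bounds the last integral by $O((\log Q_j)^2\,\ell!^2\,T/T_0)$.

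Put $\delta_j=2^{-j}\delta$, so that $2(\gamma_j-\gamma_{j-1})=4\delta_j$. We have $\log\log Q_j\le8\log\log P_{j-1}$ and $\log P_j\ge(\log P_1)^{2^{j-1}}$. As $P_1$ is large, it follows for all $j\ge2$ that
\[
\ell!^2\le R^{4\log\log Q_j/\log P_{j-1}}\le R^{\delta_j}
\]
and
\[
V_j^3(\log Q_j)^2Q_{j-1}^2=8^j(\log P_j)^{10}e^{2\sqrt{\log P_j}}\le P_j^{\delta_j}.
\]
Inserting these bounds in \eqref{eq:level} gives
\[
\int_{\mathcal T_j}|BD|^2\,dt\ll V_j^3(\log Q_j)^2Q_{j-1}P_j^{-3\delta_j}\,\frac T{T_0}\le\frac1{Q_{j-1}}\cdot\frac T{T_0}.
\]
The sum over $j\ge2$ is $O(Q^{-1}T/T_0)$, which is acceptable.

\subsubsection{The remaining set}

If $t\in\mathcal U$, then some block $\mathcal B$ of level $J$ has
\begin{equation}\label{eq:large}
|A_{\mathcal B}(t)|>R^{-\gamma-\delta},\qquad\text{where}\quad(\log N)^{3/\delta}\le R=R_{\mathcal B}\le N^{\eta/2}.
\end{equation}
On the Riemann Hypothesis, Lemma \ref{le:point} gives $A_{\mathcal B}(t)\ll R^{-1/2+2\delta/3}$. In that case $\gamma+\delta=\frac12-\delta$, so $\mathcal U$ is empty and we are done.

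In the unconditional case $\gamma+\delta=2\delta$. Take $\ell=\lceil(k+2)\log N/\log R\rceil$, so that $N^{k+2}\le R^\ell\le N^{k+3}$ and $2\ell\le\log N\le R^\delta$. By Lemma \ref{le:mvt},
\[
\int_{-T}^T|A_{\mathcal B}(t)|^{2\ell}\,dt\ll(2R)^\ell\,\ell!\,\Big(\sum_{p\in\mathcal B}\frac1{p^2}\Big)^\ell\le(2\ell)^\ell\le R^{\delta\ell}.
\]
So \eqref{eq:large} holds on a subset of $[-T,T]$ of measure $O(R^{5\delta\ell})=O(N^\sigma)$. There are at most $V_J\ll(\log N)^2$ blocks of level $J$, whence $\meas\mathcal U\ll N^\sigma(\log N)^2$.

On the other hand, applying Lemma \ref{le:point} to the sums $Z$ in \eqref{eq:D} gives $D(t)\ll N^{-\sigma}$ on $\mathcal U$. Since $B(t)\ll1$ and $c\le\sigma/2$,
\[
\int_{\mathcal U}|BD|^2\,dt\ll N^{-\sigma}(\log N)^2\ll Q^{-c}.
\]
This proves \eqref{eq:saving}, and with it Proposition \ref{pr:weight}.

\end{document}
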